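\documentclass[12pt]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{geometry}
\usepackage[bookmarks=false]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\id}{\operatorname{id}}

\title[Volume-preserving flows with all orbits but one dense]{Volume-preserving flows with all orbits but one dense}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every closed, connected, orientable three-manifold, with any volume form, carries a $C^\infty$ volume-preserving flow which has one fixed point and all of whose other orbits are dense. Its only ergodic measures are the volume and the Dirac mass at the fixed point. In particular, there is a complete divergence-free vector field on $\bR^3$ with every orbit dense. This answers, for conservative flows in dimension three, a question going back to Ulam.

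The flows come from a horocycle flow by Dehn surgery. The main step is an equidistribution theorem for horocycles that jump when they cross a fixed collection of annuli.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Main results}

How few closed invariant sets can a dynamical system on a given manifold have? A map or flow is \emph{minimal} if every orbit is dense; here and below, orbits are taken in both directions of time. Problem 115 of the Scottish Book \cite{scottish}, posed by Ulam, asks for a homeomorphism of Euclidean space under which all points but one have dense orbits. It is usually studied together with the question of whether Euclidean space, or a finitely punctured sphere, supports a minimal system. Gottschalk \cite{Gottschalk58} asked the companion question of whether $S^3$ supports a minimal flow.

In dimension two the answers are negative. For flows this follows from Poincar\'e--Bendixson theory. For maps it is a theorem of Le Calvez--Yoccoz \cite{LCY97} that no finitely punctured $2$-sphere has a minimal homeomorphism. In higher dimensions, maps are more flexible: Fathi--Herman \cite{FH77} found minimal diffeomorphisms of $S^3$, and a recent preprint \cite{Ulam26} gives a solution of Ulam's problem for homeomorphisms.

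Our subject is the problem for \emph{volume-preserving flows in dimension three}. These lie on the border between the two regimes, since their return maps are area-preserving maps of surfaces. The known general theorems point towards rigidity. Fish--Hofer \cite{FH23} proved that the flow on a compact regular energy level in $\bR^4$ is never minimal, and Taubes \cite{Taubes09} proved that an exact volume-preserving flow of nonzero helicity is never uniquely ergodic. We show that a single fixed point is enough to make every other orbit dense.

\subsubsection{Closed three-manifolds}

\begin{thm}\label{thm:main}
Let $Y$ be a closed, connected, orientable $3$-manifold and let $\mu$ be a smooth volume form on $Y$ of total volume one. There are a point $y\in Y$ and a $C^\infty$ flow on $Y$ preserving $\mu$ such that:
\begin{enumerate}[(a)]
\item $y$ is fixed, and the orbit of every other point is dense in $Y$;
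\item the ergodic invariant probability measures are exactly $\mu$ and $\delta_y$.
\end{enumerate}
\end{thm}

Thus the closed invariant sets are $\emptyset$, $\{y\}$ and $Y$. We stress that the vector field and the invariant volume form are smooth on all of $Y$. A flow on $Y\setminus\{y\}$ can always be slowed down until it extends smoothly over $y$, but doing so divides an invariant density by a function that vanishes at $y$. Keeping both objects smooth requires the flux of the flow to decay at $y$ faster than its geometry degenerates, and so the construction has to be quantitative.

\subsubsection{Euclidean space and finite sets}

The case $Y=S^3$ answers the conservative form of Ulam's question for flows in three-space.

\begin{cor}\label{cor:r3}
There is a complete $C^\infty$ vector field on $\bR^3$, divergence-free for the Euclidean volume, all of whose orbits are dense.
\end{cor}

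We know of no earlier volume-preserving minimal flow on $\bR^3$, in any regularity. The next corollary shows that the Le Calvez--Yoccoz theorem has no counterpart for incompressible flows, whatever the manifold and the number of punctures.

\begin{cor}\label{cor:finite}
Let $(Y,\mu)$ be as in Theorem~\ref{thm:main} and let $\Pi\subset Y$ be a non-empty finite set. Some $C^\infty$ flow preserving $\mu$ fixes $\Pi$ pointwise and is minimal on $Y\setminus\Pi$.
\end{cor}

\subsection{Further remarks}

\subsubsection{Comparison with earlier constructions}

Anosov \cite{Anosov74} constructed ergodic volume-preserving flows on all closed manifolds of dimension at least three, and Hu--Pesin--Talitskaya \cite{HPT04} constructed Bernoulli ones. These results control almost every orbit, whereas Theorem~\ref{thm:main} controls every orbit. G.~Kuperberg \cite{Kuperberg96}, in class $C^1$, and Gonz\'alez-Prieto--Miranda--Peralta-Salas--Ramos \cite{GMPR26}, in class $C^\infty$, found volume-preserving flows on $S^3$ without fixed points or closed orbits. Their flows are made with plugs, and each plug contains a proper compact invariant set. Pries \cite{Pries08} studied systems whose dense orbits fill an open set, and raised the question of finding nearly minimal flows on all $3$-manifolds.

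The closest analogue of Theorem~\ref{thm:main}(b) is the existence of area-preserving diffeomorphisms of $S^2$ with only three ergodic measures, obtained by the Anosov--Katok method \cite{AK70, FK04}. By \cite{LCY97}, those maps have non-dense orbits besides their fixed points.

\subsubsection{Related techniques}

Changing a flow by surgery near a closed orbit of an Anosov flow goes back to Goodman \cite{Goodman83} and Fried \cite{Fried83}; we apply the surgery to the horocycle flow instead of the Anosov flow. Ginzburg \cite{Ginzburg95} used the horocycle flow as a building block for aperiodic Hamiltonian flows. Hiding a modification inside longer and thinner tubes of orbits is in the spirit of Rees \cite{Rees81} and B\'eguin--Crovisier--Le Roux \cite{BCL07}. Collapsing a set along which a system is infinitely flat is a device of Katok \cite{Katok79}. The topological input is due to Dehornoy \cite{Dehornoy15} and, when $Y\neq S^3$, to Ghrist \cite{Ghrist97}.

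\subsubsection{The fixed point}

Our vector field vanishes to infinite order at $y$, so the method gives no real-analytic examples. Also, two cylinders of orbits are asymptotic to $y$, one in each direction of time. The fixed point is therefore not a stopped point of a nonsingular flow, and we make no claim about Gottschalk's question.

\subsection{Outline}

In \S\ref{sec:main} we define horocycles with jumps, state three propositions about them, and deduce the results above. In \S\ref{sec:shrink} we prove a factorization lemma for area-preserving maps. It is used in \S\ref{sec:equi} to prove the equidistribution result, Proposition~\ref{prop:equi}. In \S\ref{sec:smooth} we turn jumps into a smooth flow, proving Proposition~\ref{prop:smooth}. Appendix~\ref{sec:surgery} identifies the resulting manifolds, proving Proposition~\ref{prop:surgery}.

\section{Proofs of the main results}\label{sec:main}

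The plan is as follows. Every $Y$ can be obtained by surgery on closed orbits $c_0,\dots,c_m$ of one particular geodesic flow. After the surgery, the horocycle flow acquires jumps near these curves, and one side of $c_0$ becomes a neighborhood of the fixed point. The jumps would normally create new invariant sets. However, a horocycle meets $c_0\cup\dots\cup c_m$ at most once, so the horocycles passing near these curves fill long embedded tubes. Each tube returns close to $c_0$, and there we insert further jumps. Their effect is to replace the original jumps by much smaller copies, as seen from outside the tube. Repeating this at all scales, we get a system which, for every $n$, agrees outside $n$ thin tubes with one whose orbits are made of extremely long horocycle segments.

\subsection{Coordinates near closed geodesics}

Let $\Gamma<\operatorname{PSL}_2(\bR)$ be the $(2,3,7)$ triangle group, and let $M:=\Gamma\backslash\operatorname{PSL}_2(\bR)$, a closed $3$-manifold. For a small $\epsilon>0$ chosen below, let $g_s$, $h_t$, $h^*_u$ be the flows on $M$ given by right multiplication by
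$$\begin{pmatrix} e^{s/2}&0\\0&e^{-s/2}\end{pmatrix},\qquad \begin{pmatrix}1&\epsilon t\\0&1\end{pmatrix},\qquad \begin{pmatrix}1&0\\ \epsilon u&1\end{pmatrix}.$$
They satisfy $g_s\circ h_t=h_{e^{-s}t}\circ g_s$ and $g_s\circ h^*_u=h^*_{e^su}\circ g_s$. We write $X$ for the generator of $h$ and call its orbits \emph{horocycles}.

Fix distinct closed orbits $c_0,\dots,c_m$ of $g$, with least periods $\ell_i$. Identify $c_i$ with $\bR/\ell_i\bZ$, and let $C$ be the union of the $c_i$. Define
$$\kappa:C\times\bR^2\to M,\qquad \kappa(\theta,u,t):=h_t(h^*_u(\theta)).$$
This is a local diffeomorphism, and we normalize the Haar form so that $\kappa^*\vol=du\wedge d\theta\wedge dt$. The closed $2$-form $\omega:=\iota_X\vol$ is then $du\wedge d\theta$ in these coordinates. We have
\begin{equation}\label{eq:scaling}
g_s(\kappa(\theta,u,t))=\kappa(\theta+s,e^su,e^{-s}t).
\end{equation}

\begin{lem}\label{lem:embedded}
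For each $T>0$ there is $\delta>0$ such that $\kappa$ is injective on $C\times[-\delta,\delta]\times[-T,T]$.
\end{lem}

\begin{proof}
Since $\kappa$ is a local diffeomorphism, it is enough to prove injectivity on $C\times\{0\}\times\bR$. If $\theta$ and $h_t(\theta)$ both lie in $C$, then so do $g_s(\theta)$ and $h_{e^{-s}t}(g_s(\theta))$, for every $s$. The compact curve $C$ is nowhere tangent to $X$, so letting $s\to\infty$ gives $t=0$.
\end{proof}

Choose $\epsilon$ so that $\kappa$ is injective on $C\times[-1,1]^2$. We identify $\Sigma:=C\times(-1,1)$ with the transversal $\kappa(\Sigma\times\{0\})$, and set
$$E:=M\setminus\kappa(C\times[-1,1]^2).$$
By \eqref{eq:scaling}, $\kappa$ is injective on $C\times[-a,a]\times[-1/a,1/a]$ for each $a\in(0,1)$. Consequently,
\begin{equation}\label{eq:return}
\text{two visits of a horocycle to }\Sigma\cap\{|u|<a\}\text{ are at least }2/a\text{ apart in time.}
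\end{equation}

Call a function on $M$ \emph{regular} if it is bounded, Borel, and continuous outside a null set. Write $\bar f$ for the mean of $f$ with respect to $\vol$. Furstenberg \cite{Furstenberg73} proved that $h$ is uniquely ergodic. Hence the average of a regular function $f$ over a horocycle segment tends to $\bar f$, uniformly, as the duration of the segment tends to infinity. In particular, every half-horocycle is dense.

\subsection{Horocycles with jumps}

We divide $\Sigma\setminus c_0$ into the annuli
$$D_-:=c_0\times(-1,0),\qquad D_0:=c_0\times(0,1),\qquad D_i:=c_i\times(-1,1)\quad(1\le i\le m),$$
and write $D:=D_0\cup\dots\cup D_m$. The coordinate $z=\sqrt{u}\,e^{2\pi i\theta/\ell_0}$ identifies $D_0$ with the punctured unit disk, and $\omega$ with a constant multiple of the Euclidean area form. Hamiltonians may depend on a time $s\in[0,1]$, and the vector field $X_K$ of a Hamiltonian $K$ is defined by $\iota_{X_K}\omega=dK$.

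Fix signs $\sigma_1,\dots,\sigma_m\in\{\pm1\}$. Fix also a smooth nondecreasing function $\chi:\bR\to[0,1]$ which vanishes on $(-\infty,-1/2]$ and satisfies $\chi(u)+\chi(-u)=1$. A \emph{jump map} $F$ consists of the following data.
\begin{enumerate}[label=(J\arabic*)]
\item\label{j1} On $D_i$ for $i\geq1$, the Dehn twist $F(\theta,u)=(\theta+\sigma_i\ell_i\chi(u/b),u)$, where $0<b<1/4$.
\item\label{j2} On $D_0$, the time-one map of a smooth Hamiltonian on the unpunctured disk, supported in $\{u<1/4\}$, such that $F(0)\neq0$.
\item\label{j3} On $D_-$, the time-one map of an isotopy generated by a Hamiltonian $K$ which vanishes for $|u|\geq1/4$. We require that $K$, and each of its iterated partial derivatives in the variables $(\theta,\log|u|,s)$, be $O(|u|^{1/2})$ as $u\to0$.
\end{enumerate}
As a map of $\Sigma$, $F$ is undefined on $c_0$ and at the point $F^{-1}(0)\in D_0$. Its image misses $c_0$ and the point $F(0)\in D_0$.

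An \emph{$F$-trajectory} follows the flow $h$, except that whenever it arrives at a point $p\in\Sigma$, it continues from $F(p)$. It ends if $F(p)$ is undefined, and in backward time it ends at points outside the image of $F$. Trajectories are always extended as far as possible.

Finally, let $Y(C,\sigma)$ be the closed manifold obtained from $M$ as follows. For $i\geq1$, cut along $D_i$ and reglue by the twist in \ref{j1}. Then remove $c_0$, and perform the Dehn filling in which the circles $c_0\times\{(u,t)\}$ bound disks.

\subsection{Three propositions}

The first proposition is topological.

\begin{prop}\label{prop:surgery}
Every closed, connected, orientable $3$-manifold is diffeomorphic to $Y(C,\sigma)$ for some $C$ and $\sigma$. For $S^3$ one can take $m=0$.
\end{prop}

The second contains the dynamics.

\begin{prop}\label{prop:equi}
For any $C$ and $\sigma$ there is a jump map $F$ such that:
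\begin{enumerate}[(a)]
\item every $F$-trajectory is infinite in at least one direction of time;
\item along every infinite half of an $F$-trajectory, the time averages of any continuous $f:M\to\bR$ converge to $\bar f$.
\end{enumerate}
\end{prop}

The third converts jumps into smooth data. A nowhere vanishing $2$-form on a $3$-manifold has a one-dimensional kernel, and we call the integral curves of the kernel its \emph{leaves}. We regard $E$ as an open subset of $Y(C,\sigma)$.

\begin{prop}\label{prop:smooth}
For any jump map $F$ there is a smooth closed $2$-form $\eta$ on $Y(C,\sigma)$ such that:
\begin{enumerate}[(a)]
\item $\eta=\omega$ on $E$, and $\eta$ vanishes at exactly one point $y$;
\item every leaf of $\eta$ in the complement of $y$ meets $E$, and it crosses $E$ in the same sequence of segments as some $F$-trajectory;
\item if that trajectory ends in forward or backward time, then the leaf converges to $y$ in the same direction.
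\end{enumerate}
\end{prop}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}
Identify $Y$ with some $Y(C,\sigma)$ by Proposition~\ref{prop:surgery}. Take $F$ from Proposition~\ref{prop:equi}, and then $\eta$ and $y$ from Proposition~\ref{prop:smooth}. After changing the sign of $\mu$ if necessary, which does not change the associated measure, the function $\rho:=\vol/\mu$ is positive on $E$. Define a vector field $Z$ by $\iota_Z\mu=\eta$. It is smooth, it preserves $\mu$ because $\eta$ is closed, and it vanishes only at $y$. Its other orbits are the leaves of $\eta$, and $Z=\rho X$ on $E$.

Let $x\neq y$. By Propositions~\ref{prop:smooth}(b) and \ref{prop:equi}, the closure of the orbit of $x$ contains $E$. This closure is invariant and every orbit other than $\{y\}$ meets $E$, so it is all of $Y$. This proves (a).

Let $\nu\neq\delta_y$ be an ergodic probability measure, so that $\nu(\{y\})=0$. Countably many images of $E$ under the flow cover $Y\setminus\{y\}$, and hence $\nu(E)>0$. Choose a point whose forward orbit equidistributes to $\nu$. This forward orbit does not converge to $y$, so it follows an infinite half of an $F$-trajectory. For $f\in C_c(E)$, the integral of $f$ along a piece of the orbit equals the integral of $f/\rho$ along the corresponding piece of the trajectory. Fix $f_0\in C_c(E)$ with $f_0\geq0$ and $\int f_0\,d\nu>0$. Proposition~\ref{prop:equi}(b) gives
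$$\frac{\int f\,d\nu}{\int f_0\,d\nu}=\frac{\int(f/\rho)\vol}{\int(f_0/\rho)\vol}=\frac{\int f\mu}{\int f_0\,\mu}.$$
So $\nu$ is a constant multiple of $\mu$ on $E$. By invariance it is the same multiple on $Y\setminus\{y\}$, and therefore $\nu=\mu$. Finally, the ergodic decomposition of $\mu$ involves some measure other than $\delta_y$, so $\mu$ is itself ergodic. This proves (b).
\end{proof}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:r3}]
Let $Z$ be the vector field of Theorem~\ref{thm:main} on $S^3$, and identify $S^3\setminus\{y\}$ with $\bR^3$. Choose a smooth function $f:\bR^3\to(0,1]$ such that $\mu/f$ has infinite total volume. Then $fZ$ is complete, has the same orbits as $Z$, and preserves $\mu/f$. By Greene--Shiohama \cite{GS79}, any volume form of infinite total volume on $\bR^3$ is carried to the Euclidean one by a diffeomorphism.
\end{proof}

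\begin{proof}[Proof of Corollary~\ref{cor:finite}]
Let $Z$ be as in Theorem~\ref{thm:main} and put $\eta=\iota_Z\mu$. By ergodicity, both halves of almost every orbit are dense. Choose $\#\Pi-1$ points on distinct orbits of this kind. Let $q:Y\to Y$ be a smooth homeomorphism which has the form $x\mapsto|x|^2x$ in a chart around each chosen point and is a local diffeomorphism elsewhere. The smooth closed form $q^*\eta$ has exactly $\#\Pi$ zeros. Each of its leaves is the preimage of a non-constant orbit of $Z$, or of a half of one of the chosen orbits, and so is dense. Move the zeros to $\Pi$ by a diffeomorphism, and take the vector field dual to the resulting form with respect to $\mu$.
\end{proof}

\section{Shrinking a jump}\label{sec:shrink}

Here we fix the jump on $D$, and show that it can be turned into an arbitrarily small copy of itself using a bounded number of maps supported in rectangles.

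\subsection{The basic jump}

Set $\lambda:=e^{\ell_0}$ and $S(\theta,u):=(\theta,u/\lambda)$. On the disk, $S(z)=\lambda^{-1/2}z$. For a compactly supported diffeomorphism $\phi$ of the disk or of an annulus $D_i$, and $k\geq0$, write
$$\phi^{(k)}:=S^k\phi S^{-k},$$
extended by the identity.

Write $z=x_1+ix_2$, and fix a function $\beta$ supported in $(-1/2,1/2)$ and equal to $1$ near $0$. Given an increasing diffeomorphism $\psi$ of $\bR$ supported in $(-1/2,1/2)$, let $v_s$ be the vector field generating the isotopy $(1-s)\id+s\psi$. Let $\widehat\psi$ be the time-one map of the Hamiltonian $x_2\beta(x_2)v_s(x_1)$ with respect to $dx_1\wedge dx_2$. Near the horizontal diameter,
\begin{equation}\label{eq:lift}
\widehat\psi(x_1,x_2)=(\psi(x_1),\,x_2/\psi'(x_1)).
\end{equation}
If $\psi$ is the identity near $0$, then the whole isotopy defining $\widehat\psi$ is the identity near the vertical diameter.

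Fix one such $\psi$ with $\psi(0)>0$, and let $R:=\widehat\psi$. Define $J$ to be $R$ on the disk, and $J(\theta,u):=(\theta+\sigma_i\ell_i\chi(u),u)$ on $D_i$ for $i\geq1$.

\subsection{Factorization}

A family of maps depending on an integer $d\geq1$ is \emph{moderate} if for each $k$ there is a constant $C_k$ such that the derivatives of order at most $k$ are bounded by $C_k^d$. For isotopies and Hamiltonians, the time $s$ counts as a variable. We use two observations.
\begin{enumerate}[label=(M\arabic*)]
\item\label{m1} Consider a composition of $O(d)$ maps which are moderate with common constants, and whose first derivatives are bounded independently of $d$. It is moderate. Indeed, by the chain rule a $k$-th derivative is a sum of $O(d^k)$ terms, each a product of $O(kd)$ first derivatives and at most $k$ higher ones.
\item\label{m2} A moderate area-preserving isotopy, starting at the identity and compactly supported in an open rectangle or half-disk, is generated by a moderate compactly supported Hamiltonian. Indeed, the inverse isotopy is moderate because the Jacobian is one. So the generating vector field is moderate, and the Hamiltonian is obtained from it by integration.
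\end{enumerate}

\begin{lem}\label{lem:factor}
There are an integer $N$ and sets $I_j\subset C$ for $1\le|j|\le N$, each meeting every $c_i$ in a proper closed arc, with the following property. For every $d\geq1$,
\begin{equation}\label{eq:factor}
J^{(d)}=\alpha_N\cdots\alpha_1\,J\,\alpha_{-1}\cdots\alpha_{-N},
\end{equation}
where $\alpha_j$ is the time-one map of a Hamiltonian $H_j(\theta,u,s)$ that is moderate and has compact support in $D\cap(\operatorname{Int}I_j\times\bR)$.
\end{lem}

In particular each $\alpha_j$ is the identity near the center of the disk.

\begin{proof}
It suffices to treat each component of $D$ separately, since we can insert identity maps to make the numbers of factors agree. Steps 1 and 2 handle the disk and Step 3 the other annuli.

\medskip
\noindent\textbf{Step 1:} We first relate $R^{(1)}$ to $R$. Let $\psi_1$ be the restriction of $R^{(1)}$ to the horizontal diameter. Both $\psi^{-1}(0)$ and $\psi_1^{-1}(0)$ lie in $(-1/2,0)$. So there is an increasing diffeomorphism $q$, supported in $(-1/2,0)$, which agrees with $\psi^{-1}\psi_1$ near $\psi_1^{-1}(0)$. Then $p:=\psi_1q^{-1}\psi^{-1}$ is the identity near $0$, and $\psi_1=p\,\psi\,q$. Put $P:=\widehat p$ and $Q:=\widehat q$, and define $B$ by
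\begin{equation}\label{eq:onestep}
R^{(1)}=BPRQ.
\end{equation}
By \eqref{eq:lift}, $B$ is the identity near the horizontal diameter. It therefore restricts to compactly supported area-preserving diffeomorphisms of the open upper and lower half-disks. The group of such diffeomorphisms of an open half-disk is connected, by the theorems of Smale \cite{Smale59} and Moser \cite{Moser65}. Fix an area-preserving isotopy $B_s$ from the identity to $B$, compactly supported in the union of the two half-disks.

\medskip
\noindent\textbf{Step 2:} We now iterate. Conjugating \eqref{eq:onestep} by powers of $S$ gives $R^{(d)}=\mathbf{B}\mathbf{P}R\,\mathbf{Q}$, where
\begin{gather*}
\mathbf{P}:=P^{(d-1)}\cdots P^{(0)},\qquad \mathbf{Q}:=Q^{(0)}\cdots Q^{(d-1)},\\
\mathbf{B}:=B^{(d-1)}P^{(d-1)}\cdots B^{(0)}P^{(0)}\,\mathbf{P}^{-1}.
\end{gather*}
Join the identity to $\mathbf P$ and to $\mathbf Q$ by running the defining isotopies of all their factors simultaneously. These two isotopies are the identity near the vertical diameter. Join the identity to $\mathbf B$ by replacing each $B$ with $B_s$ and leaving each $P$ unchanged. This isotopy is the identity near the horizontal diameter, since $P$ preserves that diameter.

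Conjugation by $S^k$ is conjugation by a homothety. It does not increase first derivatives, and for $k<d$ it multiplies derivatives of order $l$ by at most $\lambda^{ld/2}$. So the three isotopies are moderate by \ref{m1}. Each splits into two commuting isotopies supported in opposite open half-disks, and by \ref{m2} these have moderate Hamiltonians. They are all supported in $\{|z|\geq c\lambda^{-d/2}\}$ for a constant $c>0$, so the Hamiltonians remain moderate in the coordinates $(\theta,u)$. In these coordinates a half-disk is a rectangle over half of $c_0$. We take $\alpha_{-1},\alpha_{-2}$ to be the two parts of $\mathbf Q$, $\alpha_1,\alpha_2$ those of $\mathbf P$, and $\alpha_3,\alpha_4$ those of $\mathbf B$.

\medskip
\noindent\textbf{Step 3:} Let $i\geq1$. Fix a smooth $\zeta:c_i\to[0,1]$ which equals $0$ on one open arc and $1$ on another. Fix an integer $N'\geq2\ell_i\sup|\zeta'|$, and set
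$$W(u):=\frac{\sigma_i\ell_i}{N'}\int_{-1}^u\big(\chi(\lambda^dv)-\chi(v)\big)\,dv.$$
The integrand is odd, so $W$ is supported in $[-1/2,1/2]$. The function $W$ is moderate, and $|W'\zeta'|\le1/2$. Writing $L_s(\theta,u):=(\theta+sW'(u),u)$, we have $J^{(d)}=(L_1)^{N'}J$ on $D_i$.

For $s\in[0,1]$, the two maps
$$(\theta,v)\mapsto(\theta,\,v+sW(v)\zeta'(\theta)),\qquad(\theta,v)\mapsto(\theta+sW'(v)\zeta(\theta),\,v)$$
are diffeomorphisms of $D_i$ with the same Jacobian $1+sW'(v)\zeta'(\theta)\geq1/2$. Let $\phi_s$ be the inverse of the first followed by the second. This is a moderate area-preserving isotopy supported in $\{|u|\le1/2\}$. It is the identity over the arc where $\zeta=0$, and it equals $L_s$ over the arc where $\zeta=1$. Thus $\phi_s$ and $\phi_s^{-1}L_s$ are each compactly supported in an open rectangle over a proper arc independent of $d$. Write each of the $N'$ factors $L_1$ as $\phi_1\circ(\phi_1^{-1}L_1)$ and apply \ref{m2}.
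\end{proof}

\section{Equidistribution of trajectories}\label{sec:equi}

We now prove Proposition~\ref{prop:equi}. The maps $\alpha_j$ will be applied where long tubes around the horocycles through $C$ cross $D_-$. Unnamed constants in this section are independent of the scale $n$.

\subsection{Sections of a long tube}

Let $N$ and $I_j$ be as in Lemma~\ref{lem:factor}.

\begin{lem}\label{lem:sections}
There are $\delta,T>0$ and smooth functions $\tau_j:C\times[-\delta,\delta]\to\bR$, for $1\le|j|\le N$, such that:
\begin{enumerate}[(a)]
\item $\kappa$ is injective on $C\times[-\delta,\delta]\times[-T,T]$;
\item $-T+1<\tau_{-N}<\dots<\tau_{-1}<0<\tau_1<\dots<\tau_N<T-1$;
\item the point $\pi_j(p):=\kappa(p,\tau_j(p))$ lies in $D_-$ for all $p\in I_j\times[-\delta,\delta]$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $I_j\cap c_i=\{\theta_0+s:0\le s\le l\}$, where $l<\ell_i$. Both halves of the horocycle through $\theta_0$ are dense. So there are arbitrarily large positive and negative $t$ with $h_t(\theta_0)\in c_0\times(-e^{-\ell_i},0)$. For such $t$, \eqref{eq:scaling} gives
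$$h_{e^{-s}t}(\theta_0+s)=g_s(h_t(\theta_0))\in D_-\qquad(0\le s\le l).$$
Set $\tau_j(\theta_0+s,0):=e^{-s}t$. Choosing the times $t$ in order of increasing $|j|$, we arrange that the values of the different $\tau_j$ lie in disjoint open intervals, ordered as in (b). Since $D_-$ is transverse to $X$, each $\tau_j$ extends smoothly to a neighborhood of $I_j\times\{0\}$ with (c) still true. Shrink this neighborhood and extend $\tau_j$ arbitrarily, with values in the same interval. Then choose $T$ large, and $\delta$ small using Lemma~\ref{lem:embedded}.
\end{proof}

The maps $\pi_j:I_j\times[-\delta,\delta]\to D_-$ preserve $\omega$, because they are obtained by following $X$. By (a) and (b) they are embeddings with disjoint compact images.

\subsection{Definition of the jump map}

Set
$$a_n:=\lambda^{-n^3},\qquad b_n:=\lambda^{-n^3-n^2},\qquad d_n:=3n^2+5n+2,$$
so that $b_{n+1}=\lambda^{-d_n}b_n$ and $a_{n+1}<b_n<a_n$. Fix $n_0\geq1$ with $\lambda^{-n_0^2}<\min(\delta,1/4)$. From now on $n\geq n_0$.

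Let $\Lambda:=g_{-\ell_0}$. By \eqref{eq:scaling}, it maps horocycles to horocycles and multiplies their time by $\lambda$. On $\Sigma$ it is the composition of $S$ with the rotation $\theta\mapsto\theta-\ell_0$. This rotation is trivial over $c_0$ and commutes with the twists over the other $c_i$. Hence $\Lambda J^{(k)}\Lambda^{-1}=J^{(k+1)}$.

Apply Lemma~\ref{lem:factor} with $d=d_n$, and put $\alpha_{n,j}:=\alpha_j^{(n^2)}$. These maps are compactly supported in $U_n:=D\cap\{|u|<\lambda^{-n^2}\}$, and
\begin{equation}\label{eq:factor_n}
J^{(n^2+d_n)}=\alpha_{n,N}\cdots\alpha_{n,1}\,J^{(n^2)}\,\alpha_{n,-1}\cdots\alpha_{n,-N}.
\end{equation}
Define a diffeomorphism $G_n$ of $D_-$, extended by the identity, and an open tube $\cT_n\subset M$ by
$$G_n:=\Lambda^{n^3}\Big(\prod_j\pi_j\alpha_{n,j}\pi_j^{-1}\Big)\Lambda^{-n^3},\qquad \cT_n:=\Lambda^{n^3}\kappa\big(U_n\times(-T,T)\big).$$
We use $(p,t)\in U_n\times(-T,T)$ as \emph{tube coordinates} on $\cT_n$. One unit of $t$ in these coordinates is $1/a_n$ units of time for $h$.

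The support of $G_n$ lies in $\cT_n\cap D_-\cap\{|u|<a_n\}$. For $k>n$, the map $\Lambda^{-n^3}$ therefore takes the support of $G_k$ into $c_0\times(-\delta,0)$. Since $U_n$ contains no point of $c_0\times(-\delta,0]$, Lemma~\ref{lem:sections}(a) shows that
\begin{equation}\label{eq:disjoint}
\cT_n\text{ is disjoint from }c_0\text{ and from the support of }G_k\text{ for all }k>n.
\end{equation}
In particular the $G_n$ have pairwise disjoint supports. Define
$$F_n:=J^{(n^3+n^2)}\ \text{ on }D,\qquad F_n:=\prod_{k\geq n}G_k\ \text{ on }D_-.$$
Note that $F_n$ is the identity outside $\{|u|<a_n\}$.

\begin{lem}\label{lem:admissible}
The map $F:=F_{n_0}$ is a jump map.
\end{lem}

\begin{proof}
Conditions \ref{j1} and \ref{j2} are clear. The map $G_n$ is generated by $K_n(\theta,u,s)=a_n\widetilde K_n(\theta,u/a_n,s)$, where
$$\widetilde K_n=\lambda^{-n^2}\sum_jH_j\circ S^{-n^2}\circ\pi_j^{-1}.$$
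As $d_n=O(n^2)$, the $C^k$ norm of $\widetilde K_n$ is at most $C_k^{n^2}$ for some constant $C_k$. Its support lies in the union of the images of the $\pi_j$, which is a fixed compact subset of $D_-$. So $|u|$ is comparable to $a_n$ on the support of $K_n$. There, each derivative of $K_n$ in $(\theta,\log|u|,s)$ is $O(a_nC_k^{n^2})=O(a_n^{1/2})$. The supports of the $K_n$ are disjoint, for the same reason as those of the $G_n$. Hence $K=\sum_nK_n$ satisfies \ref{j3}.
\end{proof}

\subsection{Passing from one scale to the next}

A \emph{passage} of a trajectory through $\cT_n$ is a maximal piece of it contained in $\cT_n$. It is \emph{complete} if it enters at $t=-T$ and leaves at $t=T$.

\begin{lem}\label{lem:passage}
There is a bijection between $F_n$-trajectories and $F_{n+1}$-trajectories under which the pieces outside $\cT_n$ are unchanged, and each passage is replaced by a passage with the same entrance and exit, when these exist. For both maps, every passage lasts between $1/a_n$ and $C_0/a_n$, where $C_0:=2T(2N+2)$.
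\end{lem}

\begin{proof}
The maps $F_n$ and $F_{n+1}$ agree outside $\cT_n$, and neither moves a point into or out of $\cT_n$. By \eqref{eq:disjoint} and Lemma~\ref{lem:sections}(a), their nontrivial jumps inside $\cT_n$ are as follows, in tube coordinates. An $F_{n+1}$-trajectory jumps by $J^{(n^2+d_n)}$ on $\{t=0\}$. An $F_n$-trajectory jumps by $J^{(n^2)}$ on $\{t=0\}$, and from $(p,\tau_j(p))$ to $(\alpha_{n,j}(p),\tau_j(\alpha_{n,j}(p)))$ on the graph of each $\tau_j$.

By \eqref{eq:factor_n}, in both systems a trajectory entering over $p$ leaves over $J^{(n^2+d_n)}(p)$, unless this point is the center of the disk. Since every $\alpha_{n,j}$ fixes the center, in that case both trajectories end on $\{t=0\}$. Likewise, each system has exactly one trajectory that begins inside $\cT_n$, and it leaves over $J^{(n^2+d_n)}(0)$. This gives the bijection.

A passage consists of at most $2N+2$ vertical segments, each of length at most $2T$. It contains the first or the last unit of the tube. This gives the bounds on its duration.
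\end{proof}

Next we transport functions from one scale to the next.

\begin{lem}\label{lem:functions}
Let $f$ be regular. There are regular functions $f_n$, for $n\geq n_0$, with $f_{n_0}=f$ and:
\begin{enumerate}[(a)]
\item $f_{n+1}=f_n$ outside $\cT_n$, and $\sup|f_{n+1}|\le C_0\sup|f_n|$;
\item the integral of $f_n$ along a complete $F_n$-passage through $\cT_n$ equals the integral of $f_{n+1}$ along the corresponding $F_{n+1}$-passage;
\item $\bar f_n=\bar f$;
\item there are $\epsilon_n\to0$ such that the average of $f_n$ over any horocycle segment of duration at least $2/a_n$ is within $\epsilon_n$ of $\bar f$.
\end{enumerate}
\end{lem}

\begin{proof}
\noindent\textbf{Step 1:} We construct the functions and check (a)--(c). For $p\in U_n$, let $V(p)$ be the integral of $f_n\,dt$, in tube coordinates, along the $F_n$-passage entering over $p$. On $\cT_n$, define $f_{n+1}(p,t)$ to be $V(p)$ for $t<-T+1$ and $0$ otherwise. Outside $\cT_n$, set $f_{n+1}:=f_n$. Then (a) and (b) hold.

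The level $\{t=0\}$ and the graphs of the $\tau_j$ cut the tube into $2N+2$ layers. Thus $V$ is a sum of $2N+2$ terms. Each term is the integral of $f_n$ over the vertical fibers of one layer, composed with an area-preserving diffeomorphism of $U_n$, where we ignore one point of the disk. By Fubini's theorem, $\int_{U_n}V\omega=\int_{U_n\times(-T,T)}f_n\,\omega\wedge dt$, which gives (c). Moreover, almost every vertical fiber meets the discontinuities of $f_n$ in a null set. By dominated convergence, $V$ is continuous almost everywhere, so $f_{n+1}$ is regular.

\medskip
\noindent\textbf{Step 2:} We bound the time that a long horocycle spends in a tube. Let $k<n$, and take a horocycle segment of duration $L\geq2/a_n$, so that $L\geq2/b_k$. The tube $\cT_k$ is a union of horocycle arcs of duration $2T/a_k$ whose midpoints lie in $\Sigma\cap\{|u|<b_k\}$. By \eqref{eq:return}, the number of these arcs that meet our segment is at most
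$$1+(L+2T/a_k)\,b_k/2=O(Lb_k).$$
So the segment spends a fraction $O(b_k/a_k)=O(\lambda^{-k^2})$ of its time in $\cT_k$.

\medskip
\noindent\textbf{Step 3:} We deduce (d). Fix $l\geq n_0$ and let $n>l$. By (a) and Step 2, the averages of $f_n$ and $f_l$ over a segment of duration at least $2/a_n$ differ by at most a constant times
$$\sup|f|\cdot\sum_{k\geq l}C_0^{k}\lambda^{-k^2}.$$
This tends to zero as $l\to\infty$. For fixed $l$, unique ergodicity shows that the average of $f_l$ tends to $\bar f_l=\bar f$ as $n\to\infty$, uniformly over such segments.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:equi}}

\begin{proof}
Take $F=F_{n_0}$, which is a jump map by Lemma~\ref{lem:admissible}. Let $\gamma$ be an $F$-trajectory, and let $\gamma_n$ be the $F_n$-trajectory obtained from it by applying Lemma~\ref{lem:passage} repeatedly. Each application changes durations by a factor of at most $C_0$. So $\gamma_n$ is infinite in the same directions as $\gamma$.

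Suppose that $\gamma$ has finite total duration $L$. Then $\gamma_n$ has duration at most $C_0^{n-n_0}L$. But $\gamma_n$ begins and ends in $\Sigma\cap\{|u|<a_n\}$, and follows a horocycle between consecutive visits to that set. By \eqref{eq:return}, its duration is at least $2\lambda^{n^3}$. This is a contradiction for large $n$, and (a) follows.

Now suppose that $\gamma$ is infinite in forward time; the backward case is identical. Apply Lemma~\ref{lem:functions} to $f$ and to the constant function $1$, obtaining functions $f_n$ and $1_n$ and a common sequence $\epsilon_n\to0$. Fix a large $n$. Cutting $\gamma_n|_{[0,L']}$ at its visits to $\Sigma\cap\{|u|<a_n\}$ divides it into horocycle segments, all but the first and last of duration at least $2/a_n$. By Lemma~\ref{lem:functions}(d),
$$\Big|\int_0^{L'}f_n(\gamma_n)\,dt-\bar fL'\Big|\le\epsilon_nL'+O_n(1),\qquad\Big|\int_0^{L'}1_n(\gamma_n)\,dt-L'\Big|\le\epsilon_nL'+O_n(1),$$
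where $O_n(1)$ is bounded independently of $L'$. By Lemma~\ref{lem:passage} and Lemma~\ref{lem:functions}(a,b), for each $L$ there is $L'$, tending to infinity with $L$, such that
$$\int_0^Lf(\gamma)\,dt=\int_0^{L'}f_n(\gamma_n)\,dt+O_n(1),\qquad L=\int_0^{L'}1_n(\gamma_n)\,dt+O_n(1).$$
The errors here come from at most two partial passages at each of the scales $n_0,\dots,n-1$. Dividing, we get
$$\limsup_{L\to\infty}\Big|\frac1L\int_0^Lf(\gamma)\,dt-\bar f\,\Big|\le\frac{(1+|\bar f|)\,\epsilon_n}{1-\epsilon_n}.$$
Letting $n\to\infty$ proves (b).
\end{proof}

\section{From jumps to smooth flows}\label{sec:smooth}

We first build a closed $2$-form that vanishes along an arc, and then collapse the arc to a point.

\begin{proof}[Proof of Proposition~\ref{prop:smooth}]
The twists in \ref{j1} preserve $\omega$. So $X$ and $\omega$ remain smooth after we cut and reglue along $D_1,\dots,D_m$, and the orbits of $X$ now make the required jumps there. The rest of the construction takes place in the box $c_0\times(-1,1)^2$, and has four steps.

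\medskip
\noindent\textbf{Step 1:} We perform the Dehn filling so that $\omega$ extends smoothly. Use coordinates $(\xi,\varphi)$ on $\bC\times\bR/2\pi\bZ$, and write $\xi=\varrho\,e^{2\pi i\theta/\ell_0}$. Fix a smooth function $w(\varphi)\geq0$ which is positive exactly where $\cos\varphi>0$. Set
$$r:=e^{-1/\varrho}+\varrho^2w(\varphi),\qquad(u,t):=(r\cos\varphi,\,r\sin\varphi).$$
For each $\varphi$, the function $r$ has positive derivative in $\varrho>0$. So these formulas identify $\{0<r<1/2\}$ diffeomorphically with $c_0\times\{0<u^2+t^2<1/4\}$. Gluing in the open solid torus $\{r<1/2\}$ makes the circles $c_0\times\{(u,t)\}$ bound disks, and so produces $Y:=Y(C,\sigma)$.

We have $\omega=d(u\,d\theta)$ and
$$u\,d\theta=\cos\varphi\,\big(w(\varphi)+\varrho^{-2}e^{-1/\varrho}\big)\,\varrho^2d\theta.$$
The form $\varrho^2d\theta$ is smooth on $\bC$, and its differential is an area form. Hence $\omega$ extends smoothly to $Y$. It vanishes exactly on the arc
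$$A:=\{\xi=0,\ \cos\varphi\le0\},$$
and it vanishes there to infinite order.

Put $v:=\sin\varphi=t/\sqrt{u^2+t^2}$. Where $u\neq0$, the functions $(\theta,u,v)$ are coordinates, and $X$ is a positive multiple of $\partial_v$. Near the open arc $\{\xi=0,\ \cos\varphi>0\}$, the function $u/\varrho^2$ is smooth and positive, and $z=(u/\varrho^2)^{1/2}\xi$. So $(z,v)$ are smooth coordinates on the union of this open arc with $\{u>0\}$.

\medskip
\noindent\textbf{Step 2:} We insert the remaining jumps. Let $K$ denote the Hamiltonian from \ref{j2} on the disk and the one from \ref{j3} on $D_-$. Set
$$\eta':=\omega+d\big(K(\theta,u,\chi(v))\,\chi'(v)\,dv\big).$$
The added term is supported where $|v|\le1/2$ and $|u|\le1/4$, which is inside the solid torus. On the side $\cos\varphi>0$ it is smooth, by the last sentence of Step 1. On the other side, where $|v|\le1/2$, we have
$$\log|u|=-1/\varrho+\log|\cos\varphi|.$$
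There, every derivative of $\theta$ and of $\log|u|$ with respect to $(\xi,\varphi)$ is bounded by a power of $1/\varrho$. By \ref{j3}, every derivative of the added term is then bounded by $e^{-1/(2\varrho)}$ times a power of $1/\varrho$. So $\eta'$ is a smooth closed form on $Y$ which vanishes to infinite order along $A$.

It has no other zeros. Indeed, it equals $\omega$ where $|v|>1/2$, and elsewhere its restriction to a level set of $v$ equals that of $\omega$, which is an area form away from $A$.

\medskip
\noindent\textbf{Step 3:} We identify the leaves in the box. In the coordinates $(\theta,u,v)$ or $(z,v)$, the kernel of $\eta'$ is spanned by $\partial_v+\chi'(v)X_K$. A leaf entering the box at $(p,-1)$, with $p\in D_-\cup D_0$, therefore reaches $v=1/2$ over $F(p)$. It leaves the box at $(F(p),1)$, unless $F(p)$ is the center of the disk. In that case it follows the core circle to an endpoint of $A$. One further leaf comes along the core circle from the other endpoint of $A$. Since $F(0)\neq0$, it leaves the box at $(F(0),1)$. The remaining leaves lie in $\{u=0\}$, and each joins a point with $t=\pm1$ to an endpoint of $A$.

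Thus every leaf of $\eta'$ meets $E$ and crosses $E$ as an $F$-trajectory does. Where the trajectory ends, the leaf converges to a point of $A$.

\medskip
\noindent\textbf{Step 4:} We collapse the arc. Identify a neighborhood of $A$ in the solid torus with $\bR^3$, so that $A=\{(0,0)\}\times[-1,1]$, and let $y$ be the origin. Choose a compactly supported smooth $\zeta:[0,\infty)\to[0,1]$ which equals $1$ near $0$ and has $|\zeta'|<1$. For $x\neq0$, set
$$\Theta(x):=\Big(x_1,\ x_2,\ x_3+\zeta(|x|)\frac{x_3}{|x|}\Big).$$
The $x_3$-derivative of the last component is
$$1+\zeta'(|x|)\frac{x_3^2}{|x|^2}+\zeta(|x|)\frac{x_1^2+x_2^2}{|x|^3}>0.$$
So $\Theta$ maps each vertical line other than the axis onto itself, and maps the punctured axis onto the complement of $A$ in the axis. Extended by the identity, it is a diffeomorphism $Y\setminus\{y\}\to Y\setminus A$.

The derivatives of $\Theta$ are bounded by powers of $1/|x|$ near the origin, and $\operatorname{dist}(\Theta(x),A)\le|x|$. Since $\eta'$ vanishes to infinite order along $A$, the form $\eta:=\Theta^*\eta'$ extends smoothly by zero over $y$. It satisfies (a) by Step 2, and (b) and (c) by Step 3.
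\end{proof}

\appendix

\section{Identifying the manifolds}\label{sec:surgery}

This appendix proves Proposition~\ref{prop:surgery}. Let $\mathsf{A}=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. The mapping torus $N_{\mathsf A}$ of $\mathsf A$ acting on $\mathbb T^2\setminus\{0\}$ is the complement of the figure-eight knot in $S^3$. We equip it with the suspension flow, and use the following published results.
\begin{enumerate}[label=(T\arabic*)]
\item\label{t1} The flow $g$ on $M$ has a closed orbit $c_0$ bounding a genus one Birkhoff section whose return map, after collapsing the boundary to a point, is conjugate to $\mathsf A$. Hence there is a homeomorphism $M\setminus c_0\to N_{\mathsf A}$ taking orbits to orbits (Dehornoy \cite{Dehornoy15}).
\item\label{t2} The closed orbits in $N_{\mathsf A}$ are described by an embedded template in $S^3$. Apart from finitely many exceptional orbits, links of periodic orbits of the template, framed by the template, are isotopic to links of closed orbits of the flow, framed by their unstable manifolds (Birman--Williams \cite{BW83}). This template contains an isotopic copy of every embedded orientable template (Ghrist \cite{Ghrist97}; see also \cite[Chapter 3]{GHS97}).
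\item\label{t3} Every closed, connected, orientable $3$-manifold is obtained by surgery on a link in $S^3$ with all coefficients $\pm1$. Cutting along an annulus and regluing by a Dehn twist, or by its inverse, realizes the two surgeries with coefficient $\pm1$ relative to the framing given by the annulus (Lickorish \cite{Lickorish62}).
\end{enumerate}

\begin{proof}[Proof of Proposition~\ref{prop:surgery}]
Homeomorphic $3$-manifolds are diffeomorphic, so we may argue topologically. Let $c_0$ be as in \ref{t1}.

\medskip
\noindent\textbf{Step 1:} We show that our filling of $M\setminus c_0$ is $S^3$. Let $\mathsf s$ be the filling slope. It is represented by the circles $c_0\times\{u\}\subset D_0$, which lie in the local unstable manifold of $c_0$ by \eqref{eq:scaling}. Under \ref{t1}, $\mathsf s$ is therefore the slope of the annulus obtained by suspending an unstable ray of $\mathsf A$ at the origin. The core of this annulus crosses the fiber, so $\mathsf s$ is not the boundary slope of the fiber.

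The matrix $\left(\begin{smallmatrix}1&1\\1&0\end{smallmatrix}\right)$ has determinant $-1$ and square $\mathsf A$. Acting on each fiber, it defines an orientation-reversing homeomorphism of $N_{\mathsf A}$ which preserves $\mathsf s$ and the boundary slope of the fiber. Like every homeomorphism of a nontrivial knot complement, it also preserves the meridian slope \cite{GL89}. An automorphism of $\bZ^2$ of determinant $-1$ preserves at most two slopes, and the meridian is not the boundary slope of the fiber. So $\mathsf s$ is the meridian, and the filling is $S^3$.

\medskip
\noindent\textbf{Step 2:} We treat a general $Y$. By \ref{t3}, write $Y$ as surgery with coefficients $\pm1$ on a link in $S^3$, and thicken the link to a union of annuli with zero framing. By attaching strips, any finite union of disjoint annuli can be enlarged to an embedded orientable template in which their cores are periodic orbits. Do this for a union of many separated copies of our framed link, and apply \ref{t2}. Some copy avoids the exceptional orbits. By \ref{t1}, we obtain closed orbits $c_1,\dots,c_m$ of $g$ which form the given link in the sphere of Step 1, and whose unstable annuli $D_i$ have zero framing. By \ref{t3}, a suitable choice of the signs $\sigma_i$ gives $Y(C,\sigma)\cong Y$.
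\end{proof}

\end{document}
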